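\documentclass[10pt]{amsart}
\usepackage{amssymb}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\one{\mathbf{1}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\Ricci{\operatorname{Ricci}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{openproblem}[subsection]{Open Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz transform for manifolds with many Euclidean ends]
{Riesz transform and Ricci curvature for manifolds with arbitrarily many Euclidean ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete non-parabolic Riemannian manifold with $\Ricci\geq -V$, and let $q\geq 3$. We show that if $V\Delta^{-1}$ maps $L^{q/2,1}$ to $L^{q/2}$, then the Riesz transform maps $L^{q,1}$ to $L^{q,\infty}$ and is bounded on $L^p$ for $1<p<q$. No smallness, doubling or heat kernel assumption is made, and the bounds are independent of the dimension. The case $q=n$ contains the boundedness theorem of Carron, Coulhon and Hassell for manifolds with Euclidean ends.

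We deduce that if $k$ Euclidean ends are attached to $\RR^n$ by necks of arbitrary sizes and positions, then the largest possible norm of the Riesz transform on $L^p$, $2<p<n$, is comparable to $k^{(p-2)/(p(n-2))}$. We also find the exact range of $p$ for a class of manifolds with infinitely many Euclidean ends. Finally we show that our estimate is false for $q$ close to $2$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $M$ be a connected complete Riemannian manifold of dimension $n$ and infinite volume, and let $\Delta\geq0$ be its Laplacian. The Riesz transform
\begin{equation*}
T=d\Delta^{-1/2}
\end{equation*}
is an isometry of $L^2(M)$ into $L^2(M;T^*M)$. One would like to know for which other $p$ the norm $\|T\|_{p\to p}$ is finite, and what controls its size. For $1<p<2$ it is bounded in terms of $p$ alone, by a recent theorem of Chen, Jiang, Li and Li \cite{CJLL}. For $p>2$ the geometry matters, and the model result is due to Carron, Coulhon and Hassell \cite{CCH}: if $n\geq3$ and $M$ consists of a compact part and finitely many Euclidean ends, then $T$ is bounded for $1<p<n$, and it is unbounded for $p\geq n$ when there are at least two ends.

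This theorem has been extended in two ways. In the first, finitely many ends of a more general kind are attached to a compact part \cite{Ca1,HS,Ji}; a Lorentz space estimate at the critical exponent is given in \cite{He1}. In the second, flatness at infinity is replaced by a condition on the negative part $V$ of the Ricci curvature. Devyver \cite{De} obtained the range $1<p<n$, $n>3$, from a Sobolev inequality, Euclidean volume growth and $V\in L^{n/2-\epsilon}\cap L^\infty$. Chen, Magniez and Ouhabaz \cite{CMO} treated integral conditions under doubling and Gaussian upper bounds, and Carron \cite{Ca2} treated quadratic decay. The result closest to ours in generality is that of He \cite[Theorem A]{He2}: on any complete manifold,
\begin{equation}\label{He}
\|du\|_p\leq C\big(\|\Delta^{1/2}u\|_p+\|u/\rho\|_p\big),\qquad u\in C_c^\infty(M),
\end{equation}
if $\rho$ is a positive Lipschitz function with $V\leq C\rho^{-2}$.

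Our first aim is a criterion which involves $V$ itself, with no regularity or smallness, which holds on an arbitrary non-parabolic manifold, and which reaches the critical exponent with an explicit constant. Our second aim is to use it to find how the theorem of \cite{CCH} depends on the number of ends, and to let this number be infinite.

\bigskip

Here is why the number of ends has to appear. Attach $k$ Euclidean ends to $\RR^n$ by necks of unit size, spread evenly over a ball of radius $R$, and let $f$ be the characteristic function of the flat part of this ball. As long as the total capacity $k$ of the necks is smaller than the capacity $R^{n-2}$ of the ball, $\Delta^{-1/2}f$ is of size $R$ next to each neck. It has to fall to zero along each of the attached ends, so that $\|Tf\|_p^p\gtrsim kR^p$, while $\|f\|_p^p\simeq R^n$. The choice $R^{n-2}\simeq k$ gives
\begin{equation*}
\|T\|_{p\to p}\gtrsim k^{\frac{p-2}{p(n-2)}} .
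\end{equation*}
This is just what interpolation with $L^2$ would give from a bound $k^{1/n}$ at $p=n$. Since $k\simeq\int V^{n/2}$, we should look for an endpoint estimate which is linear in $V^{1/2}$.

We write $|E|$ for the volume of $E$, and $\Delta^{-1}$ for the minimal Green operator.

\begin{theorem}\label{main}
Let $M$ be a connected, complete, non-parabolic Riemannian manifold with $\Ricci\geq-V$, where $V\geq0$ is locally bounded. Let $3\leq q<\infty$, and assume that
\begin{equation}\label{hyp}
\int_M\big(V\Delta^{-1}\one_E\big)^{q/2}\leq K|E|
\end{equation}
for all sets $E$ of finite volume. Then, for all such sets and all $\lambda>0$,
\begin{equation}\label{weak}
\big|\{|T\one_E|>\lambda\}\big|\leq C_q(1+K)\lambda^{-q}|E| .
\end{equation}
Consequently $T$ maps $L^{q,1}$ to $L^{q,\infty}$, it is bounded on $L^p$ for $1<p<q$, and
\begin{equation}\label{strong}
\|T\|_{p\to p}\leq C_{p,q}\,(1+K)^{\frac{p-2}{p(q-2)}},\qquad 2<p<q .
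\end{equation}
The constants $C_q$ and $C_{p,q}$ depend only on the exponents.
\end{theorem}

Condition \eqref{hyp} is a weak form of the Rellich inequality $\|Vu\|_{q/2}\leq C\|\Delta u\|_{q/2}$. On a manifold with finitely many Euclidean ends, $V$ has compact support and the Sobolev inequality gives $\Delta^{-1}\one_E\leq C|E|^{2/n}$. So \eqref{hyp} holds with $q=n$, and we recover the boundedness part of \cite{CCH}. But $V$ need not decay. For instance \eqref{hyp} holds for every $q$ if $V$ is bounded and $\Delta$ has a spectral gap. For $V=0$ we get the dimension-free bound of Bakry \cite{Ba}.

To attach many ends, fix $n\geq3$ and a smooth function $\gamma\geq1$ on $(0,\infty)$ with $\gamma(s)=s^{-2}$ for $s\leq1/2$ and $\gamma(s)=1$ for $s\geq1$. Let $\cB$ be a locally finite family of balls $B_i=B(x_i,r_i)\subset\RR^n$ whose doubles are disjoint. Let $M_\cB$ be $\RR^n$ with the centres removed, with the metric $\gamma(|x-x_i|/r_i)^2|dx|^2$ on $B_i$ and the standard metric elsewhere. It is complete, and inversion shows that each puncture is a Euclidean end.

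\begin{theorem}\label{ends}
\emph{(i)} Let $3\leq q\leq n$, and assume that
\begin{equation}\label{packing}
\sum_{B_i\subset B(x,R)}r_i^{\,n-q}\leq KR^{n-q}\qquad\text{for all }x\in\RR^n,\ R>0 .
\end{equation}
Then \eqref{weak} and \eqref{strong} hold on $M_\cB$, with constants depending also on $n$ and $\gamma$.

\emph{(ii)} For $2<p<n$ we have, uniformly in $k\geq1$,
\begin{equation*}
\sup_{\#\cB=k}\|T\|_{p\to p}\simeq k^{\frac{p-2}{p(n-2)}} .
\end{equation*}

\emph{(iii)} Let $0<\nu\leq n-3$. Assume that all $r_i=1$, and that the set $X$ of centres satisfies $\#(X\cap B(x,R))\simeq R^\nu$ for $x\in X$ and $R\geq1$. Then, for $1<p<\infty$, $T$ is bounded on $L^p(M_\cB)$ if and only if $p<n-\nu$.
\end{theorem}

Part (ii) shows that the power of $K$ in \eqref{strong} is optimal for every integer $q\geq3$. Part (iii), applied to discrete Cantor sets, shows that the range $p<q$ is optimal for every real $q\geq3$. It is natural to expect that Theorem~\ref{main} holds for all $q>2$. This is not so.

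\begin{theorem}\label{counter}
For each $n\geq3$ there is $b>0$ with the following property. If $2<q<2+b$, there is a sequence of $n$-dimensional manifolds, each with finitely many Euclidean ends, which satisfy \eqref{hyp} with the same constant $K$, and along which $\|T\|_{p\to p}\to\infty$ for every $p>2$.
\end{theorem}

Our method is to compare $T$ with the operator $(\vec\Delta+V+\Omega)^{-1/2}d$, where $\vec\Delta$ is the Hodge Laplacian on $1$-forms and $\Omega>0$ is a potential. The idea of correcting $\vec\Delta$ by a potential appears in \cite{De,CMO}. What is new here is that the potential depends on the function being transformed: to estimate the set $\{|Tf|>\lambda\}$ we take
\begin{equation*}
\Omega=\lambda^2/\Delta^{-1}f .
\end{equation*}
Section~\ref{poisson} contains a gradient estimate for the Poisson extension of $f$. We introduce the parametrix in section~\ref{para}, and in section~\ref{error} we bound the error and prove Theorem~\ref{main}. Section~\ref{heat} gives a heat kernel test for \eqref{hyp}. Theorems~\ref{ends} and~\ref{counter} are proved in sections~\ref{many} and~\ref{small}, and section~\ref{conc} lists some open problems.

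\section{Poisson extension}\label{poisson}

\emph{Notation.} In sections~\ref{poisson}--\ref{heat}, $M$ and $V$ are as in the first sentence of Theorem~\ref{main}, $q\geq3$, and $C,c>0$ depend only on $q$. On $N=M\times(0,\infty)$ we write $\nabla$ for the full gradient, $\cD=\partial_t^2-\Delta$, and $\iint$ for the integral with respect to $d\vol\,dt$.

Fix $f\in C_c^\infty(M)$ with $0\leq f\leq1$ and $f\not\equiv0$, and set
\begin{equation*}
h=e^{-t\sqrt\Delta}f,\qquad \eta=|\nabla h|,\qquad H=(\Delta^{-1}f)^{1/2},\qquad
Q=\|f\|_1+\int_M(VH^2)^{q/2}.
\end{equation*}
The function $H^2$ is smooth, positive and superharmonic, and it is bounded by its maximum on the support of $f$. The function $h$ is positive, and $\cD h=0$. By the subordination formula $h/t$ decreases in $t$, so that $H^2=\int_0^\infty sh(\cdot,s)\,ds\geq t^2h/3$. Writing $r=H/t$, we thus have
\begin{equation}\label{hbound}
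h\leq\min(1,3r^2),\qquad\qquad \iint t\eta^2=\tfrac12\|f\|_2^2\leq Q,
\end{equation}
where the equality comes from the spectral theorem.

The next lemma is an integral version of the gradient estimate of Cheng and Yau \cite{CY}. It controls $\eta$ above the threshold
\begin{equation*}
\tau=r^\eps/t,\qquad \eps=1/(2q).
\end{equation*}

\begin{lemma}\label{CY}
We have
\begin{equation*}
\iint_{\{\eta>\tau\}}r^{3\eps}h^{-3/2}\,t^{q-1}\eta^q\leq CQ .
\end{equation*}
\end{lemma}

\begin{proof}
We apply Green's formula to the two functions
\begin{equation*}
\phi=\tau\,\Theta(\eta/\tau),\quad\text{where }\Theta(\xi)=\frac{\xi^{q+1}}{(1+\xi)^3},\qquad\text{and}\qquad w=t^{3/2}h^{1/2}H^{1/2}.
\end{equation*}
The function $\Theta$ is the $(q-2)$-th power of the convex function $\xi^a(1+\xi)^{1-a}$, where $a=(q+1)/(q-2)$. As $q\geq3$, it is convex. Also $\Theta\leq\xi\Theta'\leq(q+1)\Theta$. The function $\phi$ is of class $C^2$, and vanishes with its first two derivatives where $\eta=0$, so we may compute where $\eta>0$.

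Since $h$ is harmonic on $N$, the Bochner formula and the refined Kato inequality $|\nabla^2h|^2\geq(1+\frac1n)|\nabla\eta|^2$ give
$\cD\eta\geq|\nabla\eta|^2/(n\eta)-V\eta$.
Since $H^\eps$ is superharmonic, $\cD\tau\leq(1+\eps)(2+\eps)\tau/t^2\leq3\tau/t^2$. With $\xi=\eta/\tau$ we get
\begin{equation}\label{Dphi}
\begin{split}
\cD\phi&=\Theta'\,\cD\eta-(\xi\Theta'-\Theta)\,\cD\tau+\tau\Theta''|\nabla\xi|^2\\
&\geq\phi\Big(\frac1n|\nabla\log\eta|^2-(q+1)V-\frac{3q}{t^2}\Big).
\end{split}
\end{equation}
Next let $e_1,e_2,e_3$ be the gradients of $\log h$, $\log H^2$ and $\log t$. Then $\cD\log w\leq-\frac12|e_1|^2-\frac14|e_2|^2$, and by the Cauchy--Schwarz inequality
\begin{equation*}
|\nabla\log w|^2=\big|\tfrac12e_1+\tfrac14e_2+\tfrac18\cdot12e_3\big|^2\leq\tfrac78\big(\tfrac12|e_1|^2+\tfrac14|e_2|^2+18|e_3|^2\big).
\end{equation*}
Adding these,
\begin{equation}\label{Dw}
\cD w\leq w\Big(-\frac{\eta^2}{16h^2}-\frac18|d\log H|^2+\frac{16}{t^2}\Big).
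\end{equation}
Put $\Sigma=\frac1n|\nabla\log\eta|^2+\frac1{16}\eta^2/h^2+\frac18|d\log H|^2$. From \eqref{Dphi}, \eqref{Dw} and the definitions of $\phi$ and $w$ we have
\begin{equation*}
w\cD\phi-\phi\cD w\geq w\phi\,(\Sigma-CV-Ct^{-2}),\qquad
|w\nabla\phi-\phi\nabla w|\leq C\sqrt n\,w\phi\,(\Sigma^{1/2}+t^{-1}).
\end{equation*}

The product metric of $N$ divided by $t^2$ is complete. Hence there are compactly supported Lipschitz functions $0\leq\chi\leq1$ on $N$, increasing to $1$, with $|\nabla\chi|\leq1/(t\sqrt n)$. Multiply the first inequality by $\chi^{q+1}$, integrate by parts, and use the second together with Young's inequality. We obtain
\begin{equation*}
I:=\iint\chi^{q+1}w\phi\,\frac{\eta^2}{h^2}\leq C_0\iint\chi^{q+1}w\phi\,V+C_0\iint\chi^{q-1}w\phi\,t^{-2},
\end{equation*}
where $C_0$ depends only on $q$ and all the integrals are finite. The part of the first term where $\eta^2>4C_0Vh^2$ is at most $I/4$, and so is the part of the second where $(\chi t\eta)^2>4C_0h^2$. Therefore
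\begin{equation}\label{I}
I\leq C\iint_{\{\eta\leq CV^{1/2}h\}}w\phi V+C\iint_{\{\chi t\eta\leq C\}}\chi^{q-1}w\phi\,t^{-2}.
\end{equation}

Our choice of $\eps$ gives $w\tau^{3-q}=t^{q-1}r^{3\eps}h^{1/2}$ and $w\tau^{-q}=t^{q+2}h^{1/2}$. Using $\phi\leq\tau^{3-q}\eta^{q-2}$ and \eqref{hbound}, we bound the first term of \eqref{I} by
\begin{equation*}
C\iint V^{q/2}t^{q-1}r^{3\eps}h^{q-3/2}\leq C\int_MV^{q/2}H^q\cdot\int_0^\infty r^{3\eps-q}\min(1,r^2)^{q-3/2}\,\frac{dr}r .
\end{equation*}
The last integral converges, since $3\eps<q$ and $3\eps+q-3>0$. Using $\phi\leq\tau^{-q}\eta^{q+1}$, we bound the integrand in the second term of \eqref{I} by $(\chi t\eta)^{q-1}t\eta^2\leq Ct\eta^2$. Thus $I\leq CQ$. Finally $\phi\geq\frac18\tau^{3-q}\eta^{q-2}$ where $\eta>\tau$, and the lemma follows on letting $\chi$ increase to $1$.
\end{proof}

\begin{proposition}\label{YZ}
Let $\delta=\eps(1-1/q)$. There are functions $Y,Z\geq0$ on $M$ such that $\|Y\|_q^q+\|Z\|_{2q}^{2q}\leq CQ$ and
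\begin{equation*}
\int_t^\infty\eta(\cdot,s)\,ds\leq Y+Z\,(H/t)^\delta\qquad\text{for all }t>0 .
\end{equation*}
\end{proposition}

\begin{proof}
Let $Y=\int_0^\infty\eta\,\one_{\{\eta>\tau\}}\,dt$. By \eqref{hbound}, the weight $m=r^{3\eps}h^{-3/2}$ is at least $c\max(r^{3\eps},r^{3\eps-3})$. So $\int_0^\infty m^{-1/(q-1)}\,dt/t\leq C$ at each point of $M$, and H\"older's inequality and Lemma~\ref{CY} give $\|Y\|_q^q\leq CQ$.

Where $\eta\leq\tau$ we have $t\eta\leq(t\eta)^{1/q}r^\delta$. By H\"older's inequality for the measure $ds/s$, this part of the integral is at most $Z(H/t)^\delta$, with $Z=C(\int_0^\infty s\eta^2\,ds)^{1/(2q)}$. The bound on $Z$ follows from \eqref{hbound}.
\end{proof}

\section{Parametrix construction}\label{para}

Let $\Omega$ be a smooth function on $M$ with $\kappa^2:=\inf\Omega>0$. Let $L$ be the self-adjoint operator on $1$-forms defined by closing the quadratic form
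\begin{equation}\label{form}
\|d\omega\|_2^2+\|d^*\omega\|_2^2+\int_M(V+\Omega)|\omega|^2,\qquad\omega\in C_c^\infty(M;T^*M),
\end{equation}
and put $A=L^{1/2}$ and $S=(\Delta+\Omega)^{1/2}$. By the Bochner formula, $L$ is the rough Laplacian plus an endomorphism bounded below by $\Omega$. So \eqref{form} controls the $W^{1,2}$ norm of $\omega$, and $|e^{-tL}\omega|\leq e^{-t(\Delta+\Omega)}|\omega|$ by domination of semigroups \cite{HSU,Gu}. Subordination gives
\begin{equation}\label{dom}
|e^{-tA}\omega|\leq e^{-tS}|\omega|,\qquad \|e^{-tS}\|_{p\to p}\leq e^{-\kappa t}\quad(1\leq p\leq\infty).
\end{equation}

Our parametrix for $T$ is $A^{-1}d$. We bound its adjoint by a vector-valued form of the obstacle argument of Ouyang, Spector and Stockdale \cite{OSS} and of \cite{CJLL}.

\begin{lemma}\label{obstacle}
We have $\|d^*A^{-1}\omega\|_{q'}\leq C\|\omega\|_{q'}$, where $q'=q/(q-1)$.
\end{lemma}

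\begin{proof}
By \eqref{form}, $d^*A^{-1}$ is a contraction on $L^2$, so it is enough to prove a weak type $(1,1)$ estimate. Let $\omega\in L^1\cap L^2$ and $\ell>0$. Let $\pi$ be the nearest point projection of each fibre of $T^*M$ onto its ball of radius $\ell$. For $j\geq1$ consider the map
\begin{equation*}
\beta\mapsto(A+j)^{-1}\big(\omega+j\beta-\pi(j\beta)\big).
\end{equation*}
Since $\operatorname{Id}-\pi$ is $1$-Lipschitz, \eqref{dom} shows that this is a strict contraction of $L^1\cap L^2$. Its fixed point $\beta_j$ satisfies $A\beta_j+\zeta_j=\omega$, where $\zeta_j=\pi(j\beta_j)$. Moreover
\begin{equation*}
j\|\beta_j\|_1\leq\|\omega\|_1+\|j\beta_j-\zeta_j\|_1=\|\omega\|_1+j\|\beta_j\|_1-\|\zeta_j\|_1 .
\end{equation*}
Hence $\|\zeta_j\|_1\leq\|\omega\|_1$, which implies $\|\zeta_j\|_2^2\leq\ell\|\omega\|_1$ and $|\{|\beta_j|>\ell/j\}|\leq\|\omega\|_1/\ell$.

Along a subsequence, $\zeta_j\to\zeta$ weakly in $L^2$. Then $\beta_j\to\beta=A^{-1}(\omega-\zeta)$ weakly in $W^{1,2}$, and by local compactness we may assume convergence almost everywhere. Fatou's lemma gives $|\{\beta\neq0\}|\leq\|\omega\|_1/\ell$. Now $d^*A^{-1}\omega=d^*\beta+d^*A^{-1}\zeta$, and $d^*\beta=0$ almost everywhere on $\{\beta=0\}$. Therefore
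\begin{equation*}
|\{|d^*A^{-1}\omega|>\ell\}|\leq\|\omega\|_1/\ell+\|\zeta\|_2^2/\ell^2\leq2\|\omega\|_1/\ell .\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{compare}
Let $\alpha_t=Te^{-t\sqrt\Delta}f$. For $\omega\in L^2(M;T^*M)$, let $\Gamma_t=\int_t^\infty e^{-sS}|\omega|\,ds$. Then
\begin{equation*}
\big|\langle Tf,\omega\rangle-\langle f,d^*A^{-1}\omega\rangle\big|\leq\iint(V+\Omega)\,|\alpha_t|\,\Gamma_t .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\beta_t=A^{-1}e^{-tA}\omega$, so that $|\beta_t|\leq\Gamma_t$. With primes denoting $t$-derivatives,
\begin{equation*}
\alpha'=-dh,\quad\alpha''=d\Delta^{1/2}h,\quad d\alpha=0,\quad d^*\alpha=\Delta^{1/2}h,\quad\beta''=L\beta .
\end{equation*}
The function $F(t)=\langle\alpha',\beta\rangle-\langle\alpha,\beta'\rangle$ tends to $\langle Tf,\omega\rangle-\langle f,d^*A^{-1}\omega\rangle$ as $t\to0$, and to $0$ as $t\to\infty$. Its derivative is $F'=\langle d^*\alpha,d^*\beta\rangle-\langle\alpha,L\beta\rangle$. Take $\chi_j\in C_c^\infty(M)$ with $0\leq\chi_j\leq1$, $\chi_j\to1$ and $\|d\chi_j\|_\infty\to0$. Then $\chi_j\alpha$ is in the form domain of $L$, and
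\begin{equation*}
\langle\chi_j\alpha,L\beta\rangle=\langle d^*\alpha,d^*\beta\rangle+\langle(V+\Omega)\chi_j\alpha,\beta\rangle+o(1).
\end{equation*}
Hence $|F'(t)|\leq\int_M(V+\Omega)|\alpha_t||\beta_t|$, and we integrate in $t$.
\end{proof}

\section{Error term and Riesz transform}\label{error}

We can now estimate $Tf$ in terms of $Q$. Condition \eqref{hyp} is not yet needed.

\begin{proposition}\label{level}
For all $\lambda>0$ we have $|\{|Tf|>\lambda\}|\leq CQ\lambda^{-q}$.
\end{proposition}

\begin{proof}
Let $D=\{|Tf|>\lambda\}$. The $L^2$ bound gives $|D|\leq Q\lambda^{-2}$, so we may assume that $\lambda\geq1$ and that $Q\lambda^{-q}\leq|D|<\infty$. We apply section~\ref{para} with
\begin{equation*}
\Omega=\lambda^2/H^2,\qquad\omega=\one_D\,Tf/|Tf| .
\end{equation*}
This is allowed because $H$ is bounded. Let
\begin{equation*}
v=\int_0^\infty\Gamma_t\,dt=\int_0^\infty se^{-sS}\one_D\,ds=(\Delta+\Omega)^{-1}\one_D,\qquad\theta=\Omega v .
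\end{equation*}
The reason for our choice of $\Omega$ is that
\begin{equation}\label{theta}
0\leq\theta\leq1,\qquad\int_M\theta\leq|D| .
\end{equation}
Indeed $(\Delta+\Omega)(H^2/\lambda^2)\geq1$, so $v\leq H^2/\lambda^2$ by minimality of the Green operator. Similarly $(\Delta+\Omega)1=\Omega$ gives $(\Delta+\Omega)^{-1}\Omega\leq1$, and the second bound follows by symmetry.

Since $e^{-sS}\one_D\leq1$, splitting the integral at $s=v^{1/2}$ gives
\begin{equation*}
\int_0^\infty(H/t)^\delta\,\Gamma_t\,dt=\frac{H^\delta}{1-\delta}\int_0^\infty s^{1-\delta}e^{-sS}\one_D\,ds\leq CH^\delta v^{1-\delta/2}=C\lambda^\delta\theta^{-\delta/2}v .
\end{equation*}
Also $|\alpha_t|\leq\int_t^\infty\eta\,ds$, because $\alpha_t\to0$ in $L^2$ as $t\to\infty$. Put $U=VH^2/\lambda^2$. Then $(V+\Omega)v=(1+U)\theta$, and our assumption on $|D|$ gives $\|U\|_{q/2}\leq|D|^{2/q}$. Combining Lemmas~\ref{obstacle} and~\ref{compare} with Proposition~\ref{YZ}, we find
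\begin{equation*}
\lambda|D|\leq C\|f\|_q|D|^{1-1/q}+\int_M(1+U)\,\theta\,Y+C\lambda^\delta\int_M(1+U)\,\theta^{1-\delta/2}Z .
\end{equation*}

By \eqref{theta}, $\|\theta\|_s\leq|D|^{1/s}$ for $1\leq s\leq\infty$. As $\delta/2\leq1/(2q)$, the same bound holds for $\theta^{1-\delta/2}$ when $1/s\leq1-1/(2q)$. We apply H\"older's inequality to the four products above, with $1/s$ equal to $1-\frac1q$, $1-\frac3q$, $1-\frac1{2q}$ and $1-\frac5{2q}$ respectively. These numbers are nonnegative since $q\geq3$. The result is
\begin{equation*}
\lambda\leq C\,(Q/|D|)^{1/q}+C\lambda^\delta\,(Q/|D|)^{1/(2q)} .
\end{equation*}
Since $\lambda^\delta\leq\lambda^{1/2}$, this implies $\lambda\leq C(Q/|D|)^{1/q}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $f=\int_0^1\one_{\{f>s\}}\,ds$. By \eqref{hyp} and the inequalities of Minkowski and Jensen,
\begin{equation*}
\|V\Delta^{-1}f\|_{q/2}\leq\int_0^1\big(K|\{f>s\}|\big)^{2/q}ds\leq(K\|f\|_1)^{2/q}.
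\end{equation*}
So $Q\leq(1+K)\|f\|_1$. Approximating $\one_E$ in $L^1$ and $L^2$ by such functions $f$, we get \eqref{weak} from Proposition~\ref{level}. This restricted weak type estimate is equivalent to a bound $C(1+K)^{1/q}$ from $L^{q,1}$ to $L^{q,\infty}$, and real interpolation with $L^2$ gives \eqref{strong}; see \cite[Chapter V]{SW}. The range $1<p<2$ is \cite[Corollary 1.2]{CJLL}.
\end{proof}

\section{Heat kernel}\label{heat}

We shall check \eqref{hyp} by means of the following trace inequality. For Riesz potentials on $\RR^n$, an endpoint inequality of this kind is due to Korobkov and Kristensen \cite{KK}.

\begin{proposition}\label{trace}
Assume that $e^{-t\Delta}(V^{q/2})\leq Kt^{-q/2}$ on $M$ for all $t>0$, where $K>0$. Then \eqref{hyp} holds with constant $CK$.
\end{proposition}

\begin{proof}
Let $s=q/2$ and $\sigma=(1+s)/2$. Put $a_t=e^{-t\Delta}\one_E\leq1$ and $m_t=t^se^{-t\Delta}(V^s)\leq K$. At a given point let $I=\int_0^\infty t^sa_t^\sigma\,dt/t$. Using $a_t\leq1$ for $t\leq I^{1/s}$ and H\"older's inequality for larger $t$, we get $\int_0^\infty a_t\,dt\leq CI^{1/s}$. Since $a_{2t}^\sigma\leq e^{-t\Delta}(a_t^\sigma)$, it follows that
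\begin{equation}\label{carleson}
\int_M(V\Delta^{-1}\one_E)^s\leq C\int_0^\infty\!\!\int_Mm_ta_t^\sigma\,\frac{dt}t .
\end{equation}
Consider $J(t)=\int_Ma_t^\sigma(K+m_t)^{1-\sigma}\leq K^{1-\sigma}|E|$. We have $e^{-t\Delta}m_t=2^{-s}m_{2t}$, so H\"older's inequality gives
\begin{equation*}
a_{2t}^\sigma\leq(K+2^{-s}m_{2t})^{\sigma-1}\,e^{-t\Delta}\big(a_t^\sigma(K+m_t)^{1-\sigma}\big).
\end{equation*}
Hence
\begin{equation*}
J(t)\geq\int_Ma_{2t}^\sigma(K+2^{-s}m_{2t})^{1-\sigma}\geq J(2t)+cK^{-\sigma}\int_Mm_{2t}a_{2t}^\sigma .
\end{equation*}
As $\int_0^\infty(J(t)-J(2t))\,dt/t\leq\sup J$, the right side of \eqref{carleson} is at most $CK|E|$.
\end{proof}

\section{Manifolds with many ends}\label{many}

In this section we prove Theorem~\ref{ends}. Constants may now depend on $n$, $\gamma$ and the exponents, and in part (iii) on $X$.

\begin{proof}[Proof of \emph{(i)} and of the upper bound in \emph{(ii)}]
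With the metric of $M_\cB$, the set $2B_i\setminus\{x_i\}$ is uniformly bi-Lipschitz to the exterior of a Euclidean ball of radius $r_i$. The Sobolev inequality on that domain gives, for $u\in C_c^\infty(M_\cB)$,
\begin{equation*}
\|u\|_{L^{2n/(n-2)}(2B_i)}+r_i^{-1}\|u\|_{L^2(2B_i\setminus B_i)}\leq C\|du\|_{L^2(2B_i)} .
\end{equation*}
Let $\chi$ vanish on each $B_i$, equal $1$ outside the $2B_i$, and satisfy $|d\chi|\leq C/r_i$ on $2B_i$. Applying the Euclidean Sobolev inequality to $\chi u$ and summing over $i$, we get $\|u\|_{2n/(n-2)}\leq C\|du\|_2$ on $M_\cB$, with $C$ independent of $\cB$. So $M_\cB$ is non-parabolic, and by \cite{Da} its heat kernel is at most
\begin{equation*}
Ct^{-n/2}e^{-\dist(x,y)^2/5t}\leq Ct^{-n/2}e^{-|x-y|^2/5t}.
\end{equation*}

We can take $V=Cr_i^{-2}$ on $B_i\setminus\frac12B_i$ and $V=0$ elsewhere. The measure $V^{q/2}d\vol$ is then at most $C\sum_ir_i^{-q}\one_{B_i}\,dx$. It gives mass at most $C(1+K)R^{n-q}$ to any Euclidean ball $B(x,R)$. Indeed, the $B_i$ with $r_i\leq R$ which meet this ball lie in $B(x,3R)$, so that \eqref{packing} applies to them, and on the others $r_i^{-q}\leq R^{-q}$. Summing over dyadic annuli, $e^{-t\Delta}(V^{q/2})\leq C(1+K)t^{-q/2}$. Now (i) follows from Proposition~\ref{trace} and Theorem~\ref{main}. Any family of $k$ balls satisfies \eqref{packing} with $q=n$ and $K=k$, which gives the upper bound in (ii).
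\end{proof}

For the lower bounds let all $r_i=1$, and let $X$ be the set of centres. Call $y\in\RR^n$ \emph{free} if $\sum_{x\in X}|y-x|^{2-n}\leq1/4$. Euclidean Brownian motion started at a free point avoids all the $B_i$ with probability at least $3/4$. Hence there is $C_1=C_1(n)$ such that, if $E\supset B(y,C_1R)\setminus\bigcup B_i$, then $e^{-t\Delta}\one_E(y)\geq1/2$ for $t\leq R^2$. Integrating in $t$,
\begin{equation}\label{free}
\Delta^{-1/2}\one_E(y)\geq cR .
\end{equation}
Suppose that for each $i$ there is a unit ball $G_i$ of free points within a fixed distance of $x_i$. Then
\begin{equation}\label{hardy}
\sum_i\int_{G_i}|\Delta^{-1/2}f|^p\leq C\|Tf\|_p^p,\qquad f\in L^2,\quad 2<p<n .
\end{equation}
To see this, note that $u=\Delta^{-1/2}f$ lies in $L^{2n/(n-2)}$ and $du=Tf$. Since $p<n$, Hardy's inequality on the $i$-th end bounds the $L^p$ norm of $u$ on a unit ball of this end by the $L^p$ norm of $du$ on the end. The Poincar\'e inequality, along a chain of boundedly many balls, carries this bound to $G_i$. The sets used for different $i$ have bounded overlap.

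\begin{proof}[Proof of the lower bound in \emph{(ii)}]
Let $\ell=C_2k^{2/(n(n-2))}$, with $C_2\geq100$. Let $X$ consist of $k$ points of $\ell\ZZ^n$ lying in a ball of radius $R\simeq\ell k^{1/n}\simeq k^{1/(n-2)}$. If $9\leq|y-x_i|\leq11$, then
\begin{equation*}
\sum_{x\in X}|y-x|^{2-n}\leq\tfrac19+C\ell^{2-n}k^{2/n}=\tfrac19+CC_2^{2-n},
\end{equation*}
so $y$ is free if $C_2$ is large. Take for $E$ the concentric ball of radius $(C_1+2)R$, with the $B_i$ removed. By \eqref{free} and \eqref{hardy}, $kR^p\leq C\|T\|_{p\to p}^pR^n$. That is, $\|T\|_{p\to p}^p\geq ck^{(p-2)/(n-2)}$.
\end{proof}

\begin{proof}[Proof of \emph{(iii)}]
Let $q=n-\nu$. By (i), $T$ is bounded for $1<p<q$. By interpolation it remains to show that it is unbounded on $L^q$.

If $\dist(y,X)\geq L_0\geq1$, then $\sum_{x\in X}|y-x|^{2-n}\leq CL_0^{\nu+2-n}$, so $y$ is free if $L_0$ is large. For $L_1\geq L_0$, the $(L_0+1)$-neighbourhood of $X$ meets $B(x_i,L_1)$ in a set of measure at most $CL_0^nL_1^\nu$. So it does not cover this ball if $L_1$ is large, and the balls $G_i$ exist.

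Fix $x_0\in X$ and an integer $J$, and let $X_J=X\cap B(x_0,2^J)$. For $1\leq j\leq J$ let $E_j$ be the $(C_12^j+L_1+1)$-neighbourhood of $X_J$, with the $B_i$ removed. The set $X_J$ is covered by $C2^{(J-j)\nu}$ balls of radius $2^j$, so $|E_j|\leq C2^{J\nu+jq}$. As the $E_j$ increase, the function $f=\sum_j2^{-j}\one_{E_j}$ satisfies $\|f\|_q^q\leq CJ2^{J\nu}$. By \eqref{free}, $\Delta^{-1/2}f\geq cJ$ on $G_i$ whenever $x_i\in X_J$. Thus \eqref{hardy} gives $\|T\|_{q\to q}^q\geq cJ^{q-1}$ for every $J$.
\end{proof}

\begin{rem}
When the necks are small compared with the distances between them, (i) gives much more than one gets from \eqref{He}. If $k$ necks are spread evenly over a unit cube, then $1/\rho\gtrsim k^{1/n}$ on the flat part of the cube, whatever their radii. But for $3\leq q<n$, condition \eqref{packing} holds with $K=1$ as soon as the radii are small enough.
\end{rem}

\section{Exponents close to $2$}\label{small}

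We prove Theorem~\ref{counter}. The idea is to replace each neck in the lattice example by an opening through which Brownian motion passes easily, while almost never meeting the curvature. Here $C,c$ depend only on $n$ and $q$, and $C_k$ may also depend on $k$.

Fix an integer $m$. We choose closed discs of dimension $n-1$ in the hyperplane $\RR^{n-1}\times\{0\}$. Those of generation $j$, $1\leq j\leq m$, have radius $10^{-j}$. The first generation is one disc centred at $0$. For $j\geq2$, the centres form a maximal $3\cdot10^{-j}$-separated set among the points of the hyperplane at distance $2\cdot10^{-j}$ from the union of the earlier discs. By induction, the discs of generation at most $j$ are at least $10^{-j}$ apart. All discs lie in $B(0,1/2)$, and
\begin{equation}\label{dense}
\text{each point of each rim is within $6\cdot10^{-j}$ of a centre of generation $j$,}
\end{equation}
for every $j\leq m$. For rims of generation less than $j$ this holds, with $5$ in place of $6$, by maximality. For later ones, use repeatedly that a rim of generation $l$ lies within $3\cdot10^{-l}$ of an earlier rim.

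Let $X$ be the set of $k$ lattice points used in section~\ref{many}, and place a translate of this family of discs at each point of $X$. We call this copy of $\RR^n$ the base. For each disc take a new copy of $\RR^n$, called a sheet. Slit the base and the sheet along the disc, and join the upper side of each slit to the lower side of the other. The resulting space is flat away from the rims. Near a rim of radius $a$ its metric is
\begin{equation*}
dr^2+r^2d\vartheta^2+(a+r\cos\vartheta)^2g_{S^{n-2}},\qquad\vartheta\in\RR/4\pi\ZZ .
\end{equation*}
Let $\epsilon=10^{-m-1}$. For $r<\epsilon$ we replace this metric by
\begin{equation*}
dr^2+\epsilon^2\varphi(r/\epsilon)^2d\vartheta^2+\big(a+\epsilon\psi(r/\epsilon)\cos\vartheta\big)^2g_{S^{n-2}} .
\end{equation*}
Here $\varphi,\psi$ are fixed smooth nondecreasing functions, with $\varphi(s)=s/2$ and $\psi(s)=0$ near $0$, and $\varphi(s)=\psi(s)=s$ for $s\geq1$. We obtain a smooth manifold $M$ with finitely many Euclidean ends. Let $\rho$ be the maximum of $\epsilon$ and the distance to the rims. Then $\Ricci\geq-V$ with $V=C\epsilon^{-2}\one_{\{\rho=\epsilon\}}$, and $M$ has uniformly bounded geometry at scale $\rho$.

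The estimates \eqref{free} and \eqref{hardy} hold on $M$ uniformly in $m$; for \eqref{hardy}, let the chain pass through the centre of the first disc into its sheet. Hence
\begin{equation}\label{large}
\|T\|_{p\to p}\geq c_p\,k^{\frac{p-2}{p(n-2)}},\qquad 2<p<n ,
\end{equation}
and $T$ is unbounded for $p\geq n$ by \cite{CCH}. It remains to check \eqref{hyp}.

\begin{lemma}\label{shield}
There is $b=b(n)\in(0,1]$ such that, for $\epsilon\leq R\leq1$,
\begin{equation*}
\sup_M\Delta^{-1}\one_{\{\rho\leq R\}}\leq CR^2,\qquad\sup_{\{\rho\geq R\}}\Delta^{-1}V\leq C(\epsilon/R)^b .
\end{equation*}
For $R\geq1$ the same bounds hold with $C_k$ in place of $C$.
\end{lemma}

\begin{proof}
We first show that every $x$ with $\rho(x)\leq1$ is close to an exit. By this we mean that there are a sheet, whose disc has centre $o$ and radius $a_0$, a number $a\geq2a_0$ with $a\simeq\rho(x)$, and a path from $x$ to a point $z$ of that sheet with $|z-o|=2a$, such that the path has length at most $C\rho(x)$ and $\rho\geq c\rho(x)$ along it.

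We may assume that $x$ lies outside the smoothed tubes. If $x$ is in the base, move a distance $\rho(x)$ away from the hyperplane. By \eqref{dense} there is a disc of radius $\simeq\rho(x)$ within distance $C\rho(x)$; move horizontally to its axis, and pass through its centre. If $x$ is in a sheet whose disc has radius at most $2\rho(x)$, take $a=4\rho(x)$ and move away from the hyperplane. If it is in any other sheet, go around the nearest rim at distance $\rho(x)$ into the base, and continue as before.

Let $u=\Delta^{-1}\one_{\{\rho\leq R\}}$. It tends to $0$ at infinity, and attains its maximum $\mu$ at a point $x$ with $\rho(x)\leq R$. The Harnack inequality with bounded right-hand side, applied to $\mu-u$ along the path, gives $\mu-u(z)\leq CR^2$. On the other hand the sheet is Euclidean outside $B(o,a)$, and there $\Delta u\leq\one_{B(o,CR)}$. So the maximum principle gives $u(z)\leq2^{2-n}\mu+CR^2$. Hence $\mu\leq CR^2$.

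Now let $u=\Delta^{-1}V$ and $\mu(R)=\sup_{\{\rho\geq R\}}u$. By the first part $u\leq C$. For $C\epsilon\leq R\leq1$, the supremum $\mu(R)$ is attained at a point $x$ with $\rho(x)=R$. If $c$ is small, the function $\mu(cR)-u$ is nonnegative and harmonic on $\{\rho>cR\}$, and this set contains a $cR$-neighbourhood of the path and the part of the sheet outside $B(o,a)$. As before, its value at $z$ is at least $\mu(cR)/2$. The Harnack inequality gives $\mu(R)\leq(1-c')\mu(cR)$, with $c'=c'(n)>0$. Iteration proves the second bound.

For $R\geq1$, the first bound is proved in the same way, the end of the base serving as an exit for those of its points where $\rho>1$. The second holds because $\mu(R)\leq C_kR^{2-n}\mu(1)$, by the maximum principle on each end.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $2<q<2+b$ and $s=q/2$. For $R=2^l\epsilon$, $l\geq0$, consider the operator $f\mapsto V\Delta^{-1}(\one_{\{R\leq\rho<2R\}}f)$. Suppose that $R\leq1/2$. By Lemma~\ref{shield} and the symmetry of $\Delta^{-1}$, its norm is at most $C2^{-lb}$ on $L^1$ and $C2^{2l}$ on $L^\infty$. So its norm on $L^s$ is at most $C2^{-l\kappa}$, where $\kappa=(2+b-q)/s>0$. For $R>1/2$ the same holds with $C_k$. Summing over $l$,
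\begin{equation*}
\|V\Delta^{-1}\|_{s\to s}\leq C+C_k\epsilon^\kappa .
\end{equation*}
For each $k$ choose $m$ so large that $C_k\epsilon^\kappa\leq1$. Then \eqref{hyp} holds with $K$ independent of $k$, and \eqref{large} completes the proof.
\end{proof}

\section{Concluding remarks and open problems}\label{conc}

The assumption $q\geq3$ entered through the convexity of $\Theta$ and the convergence of an integral in Lemma~\ref{CY}, and through H\"older's inequality for the product $U\theta Y$ in Proposition~\ref{level}. For Euclidean ends it is the assumption $n\geq3$ of \cite{CCH}. Theorem~\ref{counter} shows that some restriction on $q$ is needed, but the exponent $b$ comes from a Harnack inequality, and we have not determined the exact threshold.

\begin{openproblem}
What is the infimum of the exponents $q$ for which \eqref{hyp} implies a bound on $\|T\|_{p\to p}$, $2<p<q$, in terms of $p$, $q$, $K$ and the dimension?
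\end{openproblem}

Condition \eqref{hyp} is not necessary. It takes no account of the cancellation which makes $T$ bounded for all $1<p<\infty$ when there is only one Euclidean end \cite{CCH}. On $M_\cB$, each neck separates two ends, so one may hope for an exact geometric criterion. Our lower bounds apply only when the necks are too sparse to screen one another.

\begin{openproblem}
Find the range of $p$ for which $T$ is bounded on $L^p(M_\cB)$ when the balls accumulate, in the manner of a Whitney decomposition, towards a set of dimension greater than $n-2$, uniformly in the number of generations.
\end{openproblem}

\end{document}
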